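# The limit law of the middle coefficient of a random unitary characteristic polynomial

Claude

*Autonomous unpublished manuscript*

**Abstract.** Diaconis and Gamburd asked for the limit law of the $n$-th coefficient of the characteristic polynomial of an $N\times N$ Haar unitary matrix when $n$ grows with $N$, for instance $n=\lfloor N/2\rfloor$. We determine it whenever $\min(n,N-n)\to\infty$, and we do the same for every circular $\beta$-ensemble with $\beta\ge2$. The normalized middle coefficient has two different explicit limits, one for even $N$ and one for odd $N$. We also prove that the squared modulus of the characteristic polynomial of a Haar unitary matrix, multiplied by $\sqrt{\log N}/N$, converges to critical Gaussian multiplicative chaos.

## 1. Introduction

Let $e^{it_1},\dots,e^{it_N}$ have density proportional to $\prod_{j<k}|e^{it_j}-e^{it_k}|^\beta$. For $\beta=2$ these are the eigenvalues of a Haar unitary matrix. The *secular coefficients* are defined by
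$$\chi_N(z)=\prod_{j=1}^N(1-ze^{-it_j})=\sum_{n=0}^Nc_n^{(N)}z^n .$$
Haake et al. [11] computed $\mathbb E|c_n^{(N)}|^2$, which equals $1$ for $\beta=2$. Diaconis and Gamburd [7] found the limit law for $\beta=2$ and fixed $n$, and asked what happens when $n$ grows with $N$.

### Previous results

- Najnudel, Paquette and Simm [18] proved that for $\beta=2$ the middle coefficient tends to $0$. More precisely, $(\log N)^{1/4}c^{(N)}_{\lfloor N/2\rfloor}$ and its reciprocal are tight. They found a nondegenerate limit law for $\beta>4$ and $n=o(N)$.
- Najnudel, Paquette, Simm and Vu [19] extended that law to $\beta>2$ and $n=o(N)$.
- Atherfold and Najnudel [2] found the limit law for $\beta=2$ when $N/(n\sqrt{\log n}\log\log n)\to\infty$.

These limit theorems approximate $c_n^{(N)}$ by its $N=\infty$ counterpart, and the approximation fails when $n\asymp N$. To our knowledge, no nondegenerate limit law was known in that range for any $\beta$.

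### New results

Write $n^*=\min(n,N-n)$.

**Theorem 1.** *Let $\beta=2$ and $n^*\to\infty$. In each case below, $(\pi\log n^*)^{1/4}c_n^{(N)}$ converges in law to a rotation invariant random variable $W$. Its absolute moments of every order in $(0,2)$ also converge.*

| Case | $\mathbb P(\lvert W\rvert^2>u)$ | $\mathbb E\lvert W\rvert$ |
|---|---|---|
| $\lvert N-2n\rvert\to\infty$ | $\dfrac1{1+u}$ | $\dfrac\pi2$ |
| $\lvert N-2n\rvert=1$ | $\dfrac1u-\dfrac{\log(1+2u)}{2u^2}$ | $\dfrac{\sqrt2\,\pi}3$ |
| $N=2n$ | $1-\sqrt{\dfrac u{u+2}}$ | $\sqrt2$ |

*In particular, $(\log N)^{1/4}c^{(N)}_{\lfloor N/2\rfloor}$ has exactly two subsequential limit laws.*

The general result needs some notation. Throughout, $\beta\ge2$ and $\theta=2/\beta$. Let $\lambda$ be the uniform probability measure on the unit circle $\mathbb T$, and let $\|\cdot\|$ be the norm of $L^2(\lambda)$. For a measure $\nu$ put $\hat\nu(d)=\int z^{-d}\,d\nu$, and use the same notation for functions. Put $\ell_k=\sqrt{\log k}$ if $\theta=1$, and $\ell_k=1$ if $\theta<1$.

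With independent standard complex Gaussians $\mathcal N_k$ and integers $R\ge2$, define
$$F(z)=\exp\Big(\sqrt\theta\sum_{k\ge1}\frac{\mathcal N_kz^k}{\sqrt k}\Big),\qquad r_R=\sqrt{1-1/R},\qquad H_R=\frac{R^\theta}{\ell_R},\qquad \nu_R=\frac{|F(r_R\,\cdot)|^2}{H_R}\,\lambda. \tag{1}$$
The limit $\mu=\lim_{R\to\infty}\nu_R$ is the Gaussian multiplicative chaos, which is critical when $\beta=2$. Put $M=\mu(\mathbb T)$ and $\hat\mu(\pm\infty)=0$. Finally, set
$$X_n=\sqrt{\ell_{n^*}}\;c_n^{(N)}\big/\big(\mathbb E|c_n^{(N)}|^2\big)^{1/2}.$$

**Theorem 2.** *Let $\beta\ge2$. Let $n_1,\dots,n_p$ depend on $N$, with $n_i^*\to\infty$. Suppose that $n_i-n_j\to d_{ij}$ and $n_i+n_j-N\to e_{ij}$ in $\mathbb Z\cup\{\pm\infty\}$. Then*
$$(c_N^{(N)},X_{n_1},\dots,X_{n_p})\ \Rightarrow\ (\eta,G_1,\dots,G_p).$$
*Here $\eta$ is uniform on $\mathbb T$ and independent of $\mu$. Given $(\mu,\eta)$, the vector $G\in\mathbb C^p=\mathbb R^{2p}$ is centred Gaussian with*
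$$\mathbb E[G_i\overline{G_j}\mid\mu,\eta]=\hat\mu(d_{ij}),\qquad \mathbb E[G_iG_j\mid\mu,\eta]=\eta\,\hat\mu(e_{ij}).$$
*Moreover, $\mathbb E|X_{n_i}|^{2q}\to\mathbb E|G_i|^{2q}$ for $0<q<1$.*

In both theorems $N$ may tend to infinity along a subsequence. The limits $d_{ij},e_{ij}$ always exist along some subsequence, so Theorem 2 describes all possible limits.

**Theorem 3.** *For $\beta=2$, the measures $N^{-1}\sqrt{\log N}\,|\chi_N|^2\lambda$ converge in law to $\mu$, for the weak topology. For $0<q<1$,*
$$\mathbb E\|\chi_N\|^{2q}\sim\Gamma(1-q)\Big(\frac N{\sqrt{\pi\log N}}\Big)^q.$$

Convergence of subcritical powers of $|\chi_N|$ to chaos is due to Webb [24], Nikula, Saksman and Webb [20], and Lambert and Najnudel [16]. At the critical exponent, Paquette and Zeitouni [21] constructed a derivative martingale from the associated orthogonal polynomials. Lambert, Najnudel, Paquette and Zeitouni [17] recently identified its limit with critical chaos, for all $\beta$. Theorem 3 concerns $\chi_N$ itself, with a deterministic normalization. Its proof uses neither [21] nor [17].

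### Method

Harper [13] and Soundararajan and Zaman [23] bound a random coefficient by conditioning on the early inputs. Orthogonality and Parseval's identity then turn its conditional variance into the mass of a chaos. Gu and Zhang [9] showed that, for secular coefficients of holomorphic chaos, this mechanism does not need Gaussian inputs. It needs independence, rotation invariance and moment bounds, and an exceptional input can be split off at the cost of a random phase.

We apply this idea at finite $N$, with the Verblunsky coefficients as the inputs. The exceptional input is the last one, which has modulus one. Martingale central limit theorems with a bracket frozen on blocks were used for related problems in [2, 8, 19], following [18].

There are two main new steps. Lemma 3 shows that the Szegő recursion forgets how its initial mass is distributed among frequencies. Lemma 4 shows that every bounded quadratic form is close to its conditional mean along the recursion.

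## 2. Preliminaries

Let $\eta,\gamma_1,\gamma_2,\dots$ be independent and rotation invariant, with $|\eta|=1$ and $|\gamma_k|^2\sim\mathrm{Beta}(1,k/\theta)$. Then
$$s_k:=\mathbb E|\gamma_k|^2=\frac\theta{k+\theta}\le\frac1{k+1},\qquad\mathbb E|\gamma_k|^4\le2s_k^2.$$
On $L^2(\lambda)$ let $J_kf=z^k\bar f$, and define
$$P_0=1,\qquad P_k=P_{k-1}+\gamma_kJ_kP_{k-1}. \tag{2}$$
This is the Szegő recursion, and $P_k$ is a polynomial of degree at most $k$. Write $\mathbb E_k$ for expectation given $\gamma_1,\dots,\gamma_k$.

### Known results that we use

**(A)** The polynomial $P_{N-1}+\eta J_NP_{N-1}$ has the law of $\chi_N$ [15]. From now on we take it to be $\chi_N$.

**(B)** Almost surely, $P_k$ converges locally uniformly in the open disc to a function with the law of $F$ [4, Proposition 3.1]. This rests on the central limit theorem for traces [6]. We take $F=P_\infty$ to be this limit.

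**(C)** The measures $\nu_R$ converge weakly, in probability, to a finite measure $\mu$ that almost surely has no atoms. For the convergence see [3] when $\theta<1$, and [14] or [2, Proposition 1] when $\theta=1$. For the absence of atoms see [4, §2].

**(D)** For $0<q<1$, $\sup_R\mathbb E\,\nu_R(\mathbb T)^q<\infty$.

For $\theta<1$ this holds because $\mathbb E\,\nu_R(\mathbb T)=1$. For $\theta=1$, let $F_R$ be defined as $F$, with the sum restricted to $k\le R$. Then $\mathbb E\|F_R\|^{2q}\le C_qH_R^q$ by [23, Proposition 3.2]. Now (D) follows from Jensen's inequality and the bound $\mathbb E[\|F(r_R\cdot)\|^2\mid\mathcal N_1,\dots,\mathcal N_R]\le e\|F_R\|^2$.

**(E)** Let $\theta=1$. Then $1/(\sqrt\pi M)$ is a standard exponential variable ([22]; see [2, Theorem 1] for the constant). If $\rho=|\hat\mu(1)|/M$, then $\rho^2$ is uniform on $[0,1]$ and independent of $(1-\rho^2)M$ [4, Theorem 2.1]. The critical chaos in [4] is a deterministic multiple of $\mu$; see [1] and [2, §3].

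We use (E) only for the explicit formulas in Theorems 1 and 3.

### Second moments

Constants $C$ and implied constants depend only on $\theta$ unless indicated otherwise. By (2),
$$Z_k:=\mathbb E\|P_k\|^2=\prod_{j\le k}(1+s_j)\asymp k^\theta,\qquad Z_v/Z_u\le v/u\quad(1\le u\le v).$$
Let $a_{k,n}$ be the coefficient of $z^n$ in $P_k$, for $k\le\infty$. It vanishes unless $0\le n\le k$, and
$$a_{k,n}-a_{k-1,n}=\gamma_k\overline{a_{k-1,k-n}},\qquad c_n^{(N)}=a_{N-1,n}+\eta\,\overline{a_{N-1,N-n}}. \tag{3}$$
Thus $k\mapsto a_{k,n}$ is a martingale, and $c_N^{(N)}=\eta$.

Define $b_n$ by $\sum b_nx^n=(1-x)^{-\theta}$. This sequence is nonincreasing, $b_n\asymp n^{\theta-1}$, and $(n+1)b_{n+1}=(n+\theta)b_n$. The numbers $\sigma^2_{k,n}=\mathbb E|a_{k,n}|^2$ satisfy $\sigma^2_{k,n}=\sigma^2_{k-1,n}+s_k\sigma^2_{k-1,k-n}$. Induction on $N$ gives, for $0\le n\le N$,
$$\sigma^2_{N-1,n}=\frac{N-n}N\,\frac{b_nb_{N-n}}{b_N},\qquad\text{and hence}\qquad\mathbb E|c_n^{(N)}|^2=\frac{b_nb_{N-n}}{b_N}. \tag{4}$$
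It follows that $\tau_{K,n}:=\sigma^2_{K,n}/b_n$ increases to $1$ as $K\to\infty$, and that
$$1-n/K\le\tau_{K,n}\le1. \tag{5}$$
The martingales $a_{k,n}$ are therefore bounded in $L^2$. So $a_{k,n}=\mathbb E_ka_{\infty,n}$, and $P_k(z)=\mathbb E_kF(z)$ for $|z|<1$.

For $m\ge2$ define the measure
$$\mu_m=\ell_mZ_m^{-1}|P_m|^2\lambda .$$

## 3. Two consequences of the absence of atoms

**Lemma 1.** *For $0<q<1$ we have $\sup_{m\ge2}\mathbb E(\|P_m\|^2/H_m)^q<\infty$. Moreover, $\|P_m\|_\infty^2/(mH_m)\to0$ in probability.*

*Proof.* Since $\deg P_m\le m$ and $r_m^{-m}\le2$, both the $L^2$ norm and the supremum norm satisfy
$$\|P_m\|_*\le2\|P_m(r_m\cdot)\|_*\le2\,\mathbb E_m\|F(r_m\cdot)\|_*. \tag{6}$$
For the supremum norm, the first inequality is the maximum principle for the reversed polynomial. The first claim now follows from Jensen's inequality and (D) when $q\ge1/2$, and hence for all $q$.

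Apply the Poisson inequality to the subharmonic function $|F|^2$ in the disc of radius $r_{2m}$. This gives
$$U_m:=\frac{\|F(r_m\cdot)\|_\infty^2}{mH_m}\le C\sup_{z\in\mathbb T}\int\frac{\nu_{2m}(d\zeta)}{1+m^2|z-\zeta|^2}.$$
For large $m$ we may replace $m$ in the last denominator by a fixed $T$. By (C) and equicontinuity, the resulting supremum converges in probability to the same expression with $\mu$ in place of $\nu_{2m}$. That expression tends to $0$ as $T\to\infty$, because $\mu$ has no atoms. So $U_m\to0$ in probability.

Since $U_m\le C\nu_{2m}(\mathbb T)$, (D) gives $\mathbb E\sqrt{U_m}\to0$. Now use (6). ∎

**Lemma 2.** *If $R\to\infty$ and $|d|\to\infty$, at any relative rate, then $\hat\nu_R(d)\to0$ in probability. Also, $\hat\mu(d)\to0$ in probability as $|d|\to\infty$.*

Almost sure decay of $\hat\mu$ at criticality is the subject of [5]. We need the statement for $\nu_R$, and give a direct proof.

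*Proof.* We may take $d>0$. Write $r=r_R$ and $r'=r_{2R}$. Fix $\xi\in\mathbb C$, and put $\alpha=\xi/d$ and $\psi(z)=(z+\alpha)/(1+\bar\alpha z)$. Implied constants in this proof may depend on $\xi$.

The Gaussian function $\log F$ has covariance $-\theta\log(1-z\bar z')$. From the identity
$$1-\psi(z)\overline{\psi(z')}=\frac{(1-|\alpha|^2)(1-z\bar z')}{(1+\bar\alpha z)(1+\alpha\bar z')}$$
we see that $(F\circ\psi)/F(\alpha)$ has the law of $F$. So $\hat\nu_R(d)$ has the law of
$$|F(\alpha)|^{-2}H_R^{-1}\int z^{-d}\,|F(\psi(rz))|^2\,\lambda(dz). \tag{7}$$

Substitute $\zeta=\psi(z)$. The Jacobian is $1+O(1/d)$, and
$$z^{-d}=\zeta^{-d}\Big(\frac{1-\bar\alpha\zeta}{1-\alpha\bar\zeta}\Big)^d=\zeta^{-d}e^{2i\operatorname{Im}(\xi\bar\zeta)}+O(1/d).$$
The function $\psi(z)-z$ and its derivative are $O(1/d)$ on the closed disc. Hence $\psi(rz)=r\zeta+\delta(\zeta)$ with $\|\delta\|_\infty=O(1/(dR))$.

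The inequality $\binom njr^{n-j}(r'-r)^j\le r'^n$ gives $\|F^{(j)}(r\cdot)\|/j!\le(r'-r)^{-j}\|F(r'\cdot)\|$. Since $r'-r\ge1/(4R)$, Taylor's formula yields
$$\|F(r\cdot+\,\delta)-F(r\cdot)\|=O(1/d)\,\|F(r'\cdot)\|.$$
Also $F(\alpha)\to1$, and the masses $\nu_R(\mathbb T)$ and $\nu_{2R}(\mathbb T)$ are tight. So (7) equals $I(\xi)+o_{\mathbb P}(1)$, where
$$I(\xi)=\int\zeta^{-d}e^{2i\operatorname{Im}(\xi\bar\zeta)}\,\nu_R(d\zeta).$$
Thus $\mathbb E[1\wedge|\hat\nu_R(d)|^2]-\mathbb E[1\wedge|I(\xi)|^2]\to0$ for every $\xi$.

Average over a centred complex Gaussian $\xi$ with variance $T$. The average of $|I(\xi)|^2$ is at most $\iint e^{-T|\zeta-\zeta'|^2}d\nu_R\,d\nu_R$. Dominated convergence, Jensen's inequality and (C) give
$$\limsup\mathbb E\big[1\wedge|\hat\nu_R(d)|^2\big]\le\mathbb E\Big[1\wedge\iint e^{-T|\zeta-\zeta'|^2}d\mu\,d\mu\Big].$$
The right side tends to $0$ as $T\to\infty$, because $\mu$ has no atoms.

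For the claim about $\mu$, let $R$ grow so fast with $d$ that $\hat\nu_R(d)-\hat\mu(d)\to0$ in probability. ∎

## 4. Conditional covariances

**Lemma 3.** *Let $m\ge2$ and $m\le K\le\infty$.*

*(i) We have $\mathbb E_m|a_{K,n}|^2\le16\|P_m\|^2/m$ for $n>m$, and $\sum_{n<3m}\mathbb E_m|a_{K,n}|^2\le C\|P_m\|^2$.*

*(ii) For $n\ge3m$ and $d\in\mathbb Z$,*
$$\mathbb E_m\big[a_{K,n}\overline{a_{K,n-d}}\big]=\sigma_{K,n}^2\,\frac{\hat\mu_m(d)}{\ell_m}+O\Big(\frac{\|P_m\|^2}n\Big).$$

*Proof.* By $L^2$ convergence it suffices to treat finite $K$.

*Step 1: an exact formula.* For a set $S=\{k_1>k_2>\cdots\}$ of integers in $(m,K]$, put
$$x(S)=k_1-k_2+k_3-\cdots,\qquad\gamma_S=\gamma_{k_1}\bar\gamma_{k_2}\gamma_{k_3}\cdots.$$
If $S$ is nonempty then $1\le x(S)\le k_1$. Iterating (2) gives
$$P_K=\sum_{|S|\text{ even}}\gamma_Sz^{x(S)}P_m+\sum_{|S|\text{ odd}}\gamma_Sz^{x(S)}\overline{P_m}.$$
The $\gamma_S$ are orthogonal, and $\mathbb E|\gamma_S|^2=\prod_{k\in S}s_k$. Call this product the *weight* of $S$.

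Let $A_+^K(x)$ and $A_-^K(x)$ be the total weights of the sets with $x(S)=x$ of even and odd size, respectively. Put $A^K=A^K_++A^K_-$. Orthogonality gives
$$\mathbb E_m\big[a_{K,n}\overline{a_{K,n-d}}\big]=\sum_ya_{m,y}\overline{a_{m,y-d}}\,\big[A_+^K(n-y)+A_-^K(n+y-d)\big]. \tag{8}$$

*Step 2: a pointwise bound.* Clearly $A^K(0)=1$. We claim that
$$A^K(x)\le8/m\qquad(x\ge1). \tag{9}$$
Put $B=\max(x,m)$, and let $\Sigma$ be the total weight of the sets with $x(S)\le B$. Group the elements of such a set into pairs $(k_1,k_2),(k_3,k_4),\dots$. Each pair has gap at most $B$, and an unpaired element is at most $B$. So every element is either at most $2B$, or lies in a pair whose smaller member exceeds $B$. Hence
$$\Sigma\le\prod_{m<k\le2B}(1+s_k)\prod_{B<i<k\le i+B}(1+s_is_k)\le\frac{2B}m\exp\Big(B\sum_{i>B}i^{-2}\Big)\le\frac{2eB}m.$$

Now consider the sets with $x(S)=x$. In such a set $k_1\ge B$, and $k_1$ is determined by the other elements. The sets with $k_1\le2B$ have total weight at most $s_BZ_{2B}/Z_m\le2/m$.

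If $k_1>2B$, then $k_2$ exists, $k_2>B$, and $x(S\setminus\{k_1,k_2\})\le B$. These sets have total weight at most $\Sigma\sum_{k_2>B}s_{k_2}^2\le2e/m$. This proves (9). Part (i) follows from (8) and (9).

*Step 3: regularity.* We claim that
$$|A_\pm^K(x+h)-A_\pm^K(x)|\le C/x\qquad(x>m,\ 0\le h\le m). \tag{10}$$
Splitting off the largest element gives $A^k_\pm(y)-A_\pm^{k-1}(y)=s_kA_\mp^{k-1}(k-y)$ for $k>m$. Therefore
$$A_\pm^K(x)=\sum_{y=0}^{K-x}s_{x+y}A_\mp^{x+y-1}(y).$$
Replacing $x$ by $x+h$ changes this sum in three ways.

- At most $m$ terms are removed. By (9), their total is at most $9s_x$.
- The factor $s_{x+y}$ decreases by at most $(h/x)s_{x+y}$. The total change is at most $(h/x)A^K(x)\le8/x$.
- The superscript increases by $h$. By the recursion and (9), this increases $A_\mp^{x+y-1}(y)$ by at most $8s_{x+y}$. The total change is at most $8\sum_{k\ge x}s_k^2\le8/x$.

This proves (10).

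Every nonzero term of (8) has $y$ and $y-d$ in $[0,m]$. So for $n\ge3m$, the square bracket in (8) equals $A^K(n)+O(1/n)$. Taking $d=0$ and expectations gives $A^K(n)=\sigma_{K,n}^2/Z_m+O(1/n)$. Finally, $\sum_ya_{m,y}\overline{a_{m,y-d}}=Z_m\hat\mu_m(d)/\ell_m$ by Parseval's identity. Part (ii) follows. ∎

## 5. Concentration of quadratic forms

A *form* is a bounded real-bilinear map $Q:L^2(\lambda)\times L^2(\lambda)\to\mathbb C$. We write $Q(f)=Q(f,f)$.

**Lemma 4.** *Fix $L\ge1$. For each $m$, let $K\in[m,Lm]$ be an integer and let $Q$ be a form of norm at most $1$, both deterministic. Then, as $m\to\infty$,*
$$Q(P_K)-\mathbb E_mQ(P_K)=o_{\mathbb P}(H_m).$$

*Proof.* We may assume that $Q$ is real valued and symmetric. For $m\le u\le K$, let $\Pi_u=(1+\gamma_KJ_K)\cdots(1+\gamma_{u+1}J_{u+1})$. This operator is real-linear, and $\mathbb E\|\Pi_uf\|^2=(Z_K/Z_u)\|f\|^2$. So $Q_u(f,g)=\mathbb E\,Q(\Pi_uf,\Pi_ug)$ is a deterministic form of norm at most $L$, and $\mathbb E_uQ(P_K)=Q_u(P_u)$.

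Fix $\varepsilon\in(0,1)$. For large $m$, split $(m,K]$ into at most $2L/\varepsilon$ blocks $(u,v]$ with integer endpoints and length at most $\varepsilon m$. The quantity to be bounded is the sum over blocks of the martingale differences
$$D=Q_v(P_v)-\mathbb E_uQ_v(P_v).$$

Consider one block. We have $\sum_{u<k\le v}s_k\le\varepsilon$. For $z\in\mathbb T$,
$$\mathbb E_{k-1}|P_k(z)|^4=(1+4s_k+\mathbb E|\gamma_k|^4)\,|P_{k-1}(z)|^4 .$$
So $\mathbb E_u|P_k(z)|^4\le e^5|P_u(z)|^4$ for $u\le k\le v$. The inequalities of Burkholder and Minkowski then give $(\mathbb E_u|P_k(z)-P_u(z)|^4)^{1/2}\le C\varepsilon|P_u(z)|^2$. Integrating in $z$, with Minkowski's inequality again,
$$\mathbb E_u\|P_k-P_u\|^4\le C\varepsilon^2\|P_u\|^4\qquad(u\le k\le v). \tag{11}$$

Put $\Delta=P_v-P_u$. Since $Q_v(P_u)$ is known at time $u$,
$$\mathbb E_uD^2\le\mathbb E_u\big|2Q_v(P_u,\Delta)+Q_v(\Delta)\big|^2.$$
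By the Riesz representation theorem, $Q_v(P_u,\Delta)=\operatorname{Re}\langle\Delta,g\rangle$, where $g$ is known at time $u$ and $\|g\|\le L\|P_u\|$. Orthogonality of the increments and (11) give
$$\mathbb E_u|\langle\Delta,g\rangle|^2=\sum_{u<k\le v}s_k\,\mathbb E_u|\langle J_kP_{k-1},g\rangle|^2\le\frac2m\sum_k|\langle J_kP_u,g\rangle|^2+C\varepsilon^2\|P_u\|^2\|g\|^2 .$$
The numbers $\langle J_kP_u,g\rangle=\int z^k\,\overline{P_ug}\,d\lambda$ are Fourier coefficients of a single function. By Parseval's identity, the last sum is at most $\|P_ug\|^2\le\|P_u\|_\infty^2\|g\|^2$. Bounding $Q_v(\Delta)$ by (11), we obtain
$$\mathbb E_uD^2\le CL^2\big(m^{-1}\|P_u\|_\infty^2\|P_u\|^2+\varepsilon^2\|P_u\|^4\big).$$

Let $\Lambda=\max_{m\le k\le K}\|P_k\|^2/H_m$. This variable does not depend on $\varepsilon$. It is tight, by Lemma 1 and Doob's inequality conditionally on time $m$. For fixed $\varepsilon$ the number of blocks is bounded, so the second part of Lemma 1 gives
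$$H_m^{-2}\sum_{\text{blocks}}\mathbb E_uD^2\le o_{\mathbb P}(1)+CL^3\varepsilon\Lambda^2.$$
By Lenglart's inequality, for any $\delta>0$,
$$\limsup_{m\to\infty}\mathbb P\Big(\Big|\sum_{\text{blocks}}D\Big|>\delta H_m\Big)\le\delta+\limsup_{m\to\infty}\mathbb P\big(2CL^3\varepsilon\Lambda^2>\delta^3\big).$$
Let $\varepsilon\to0$. Since $\delta$ is arbitrary, the lemma follows. ∎

## 6. Convergence to chaos

Call an error depending on $m$ and $L$ *negligible* if it tends to $0$ in probability when first $m\to\infty$ and then $L\to\infty$. By Lemma 1 and the conditional Markov inequality, an error $E$ is negligible if $\mathbb E_m|E|\le\delta(L)\|P_m\|^2/H_m$ for large $m$, where $\delta(L)\to0$.

**Proposition 5.** *For every sequence of integers $d=d(m)$, we have $\hat\mu_m(d)-\hat\mu(d)\to0$ in probability.*

*Proof.* By conjugation and passage to subsequences, we may assume that $d\ge0$ and that $d$ is constant or tends to infinity. If $d>m$, then $\hat\mu_m(d)=0$ and Lemma 2 applies. So assume $d\le m$.

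Fix an integer $L\ge2$, and put $R=Lm$ and $r=r_R$. Consider the form
$$Q^{(d)}(f,g)=\sum_{j\ge d}r^{2j-d}\hat f(j)\overline{\hat g(j-d)}.$$
It has norm at most $1$. Applying the same formula to the Taylor coefficients of $F$ gives $Q^{(d)}(F)=H_R\,\hat\nu_R(d)$.

We claim that for $K\in\{L^2m,\infty\}$ and $0\le d\le m$,
$$\mathbb E_mQ^{(d)}(P_K)=R^\theta\,\hat\mu_m(d)/\ell_m+O(\|P_m\|^2\log L). \tag{12}$$
The terms with $j<3m$ contribute $O(\|P_m\|^2)$, by Lemma 3(i) and Cauchy–Schwarz. To the others apply Lemma 3(ii). The errors are acceptable because $r^{-d}=1+O(1/L)$ and $\sum_{j\ge3m}r^{2j}/j=O(\log L)$. For the main term, use (5) together with
$$\sum_jb_jr^{2j}=R^\theta,\qquad\sum_{j<3m}b_j=O(m^\theta),\qquad\frac1K\sum_jjb_jr^{2j}\le\frac{R^{1+\theta}}K\le m^\theta .$$
These give $\sum_{j\ge3m}r^{2j-d}\sigma_{K,j}^2=R^\theta+O(m^\theta)$. Since $|\hat\mu_m(d)|/\ell_m\le Cm^{-\theta}\|P_m\|^2$, (12) follows.

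Now let $K=L^2m$. Subtracting the two cases of (12) with $d=0$, and using the martingale property, we get
$$\mathbb E_m\|(F-P_K)(r\cdot)\|^2\le C\|P_m\|^2\log L .$$
By (12), both $\mathbb E_m\|F(r\cdot)\|^2$ and $\mathbb E_m\|P_K(r\cdot)\|^2$ are at most $CL^\theta\|P_m\|^2$. So Cauchy–Schwarz gives
$$\mathbb E_m|Q^{(d)}(F)-Q^{(d)}(P_K)|\le C(L^\theta\log L)^{1/2}\|P_m\|^2.$$
By Lemma 4, $Q^{(d)}(P_K)=\mathbb E_mQ^{(d)}(P_K)+o_{\mathbb P}(H_m)$. Dividing by $H_R\sim L^\theta H_m$ and using (12), we find that $\hat\nu_{Lm}(d)-\hat\mu_m(d)$ is negligible.

For each fixed $L$, $\hat\nu_{Lm}(d)-\hat\mu(d)\to0$ in probability. This is (C) if $d$ is constant, and Lemma 2 if $d\to\infty$. The proposition follows. ∎

**Proof of Theorem 3.** On $\mathbb T$,
$$|\chi_N|^2=2|P_{N-1}|^2+2\operatorname{Re}\big(\bar\eta z^{-N}P_{N-1}^2\big).$$
Fix $d\in\mathbb Z$, and put $m=\lfloor N/3\rfloor$ and $Q(f,g)=\int z^{-N-d}fg\,d\lambda$. Since $\mathbb E\gamma_k=\mathbb E\gamma_k^2=0$, we have $\mathbb E_mP_{N-1}^2=P_m^2$. This has degree at most $2N/3$, so $\mathbb E_mQ(P_{N-1})=0$ for large $N$. By Lemma 4, each fixed Fourier coefficient of the second term above is $o_{\mathbb P}(H_N)$.

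For $\theta=1$ we have $2Z_{N-1}=N+1$. So, by Proposition 5, every Fourier coefficient of $H_N^{-1}|\chi_N|^2\lambda$ converges in probability to that of $\mu$. For positive measures this implies weak convergence in probability.

Since $\|\chi_N\|\le2\|P_{N-1}\|$, Lemma 1 shows that $(\|\chi_N\|^2/H_N)^q$ is uniformly integrable for $q<1$. Finally, $\mathbb EM^q=\pi^{-q/2}\Gamma(1-q)$ by (E). ∎

## 7. The central limit theorem

Put $w_n=(\ell_n/b_n)^{1/2}$, so that $w_n^2\asymp n/H_n$. By (3), the predictable covariation of $a_{\cdot,n}$ and $\overline{a_{\cdot,n'}}$ is
$$V_K(n,n')=\sum_{k\le K}s_k\,\overline{a_{k-1,k-n}}\;a_{k-1,k-n'}.$$
Only terms with $k\ge\max(n,n')$ can be nonzero. For $m<\min(n,n')$ we have $\mathbb E_mV_K(n,n')=\mathbb E_m[a_{K,n}\overline{a_{K,n'}}]$.

**Proposition 6.** *Along any sequence of triples $(n,n',K)$ with $n'\ge n\to\infty$,*
$$w_nw_{n'}V_K(n,n')-\tau_{K,n}\,\hat\mu(n-n')\to0\quad\text{in probability.}$$

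*Proof.* Both terms vanish if $K<n$, so assume $K\ge n$. Passing to subsequences, assume that $n'/n$ is bounded or tends to infinity, and likewise for $n'-n$. Fix an integer $L\ge3$. Put $m=\lfloor n/L\rfloor$ and $K_0=\min(K,Ln)$.

*Step 1: late times.* By Lemma 3(ii) and (5), for large $n$,
$$w_n^2\,\mathbb E_m\big[V_\infty(n,n)-V_{Ln}(n,n)\big]\le CL^{-\theta}\|P_m\|^2/H_m.$$
Also $w_{n'}^2V_\infty(n',n')$ is tight, by Lemma 1 and Lemma 3(i) applied at time $n'-1$. By Cauchy–Schwarz, $w_nw_{n'}(V_K-V_{K_0})(n,n')$ is negligible.

If $n'/n\to\infty$, then $V_{K_0}(n,n')=0$ eventually, and Lemma 2 finishes the proof. So assume that $n'/n$ is bounded. Then $w_{n'}/w_n$ is bounded. Moreover, either $w_{n'}/w_n\to1$, or $\hat\mu(n-n')\to0$ in probability. It therefore suffices to show that $w_n^2V-\tau_{K,n}\hat\mu(n-n')$ is negligible, where $V=V_{K_0}(n,n')$.

*Step 2: the conditional mean.* By Lemma 3(ii), for large $n$,
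$$w_n^2\,\mathbb E_mV=\tau_{K_0,n}\,\frac{\ell_n}{\ell_m}\,\hat\mu_m(n-n')+O\big(L^{-\theta}\|P_m\|^2/H_m\big).$$
Here $\ell_n/\ell_m\to1$, and $|\tau_{K,n}-\tau_{K_0,n}|\le1/L$ by (5). By Proposition 5, $w_n^2\mathbb E_mV-\tau_{K,n}\hat\mu(n-n')$ is negligible.

*Step 3: concentration.* It remains to prove that $V-\mathbb E_mV=o_{\mathbb P}(H_m/m)$ for fixed $L$. Fix $\varepsilon\in(0,1)$, and split $(m,K_0]$ into $O_L(1/\varepsilon)$ blocks of length at most $\varepsilon m$. Let $u(k)$ be the left endpoint of the block containing $k$, and put
$$V^\varepsilon=\sum_{m<k\le K_0}s_k\,\overline{a_{u(k),k-n}}\;a_{u(k),k-n'}.$$
Each block $(u,v]$ contributes a form of norm at most $1/m$, evaluated at $P_u$. So Lemma 4 gives $V^\varepsilon-\mathbb E_mV^\varepsilon=o_{\mathbb P}(H_m/m)$.

For $j\in\{n,n'\}$, (3) gives
$$\mathbb E_m|a_{k-1,k-j}-a_{u(k),k-j}|^2=\sum_{u(k)<i<k}s_i\,\mathbb E_m|a_{i-1,\,j-(k-i)}|^2\le16\varepsilon\|P_m\|^2/m.$$
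The last step uses Lemma 3(i), which applies because $j-(k-i)\ge3m-\varepsilon m>m$. We also have $\sum_{m<k\le K_0}s_k\le C_L$ and $\mathbb E_mV_{K_0}(j,j)\le16\|P_m\|^2/m$. By Cauchy–Schwarz,
$$\mathbb E_m|V-V^\varepsilon|\le C_L\sqrt\varepsilon\,\|P_m\|^2/m .$$
Let $n\to\infty$ and then $\varepsilon\to0$, using Lemma 1. ∎

We use the following form of the martingale central limit theorem [12, Corollary 3.1]. Consider an array of real square-integrable martingale differences, all adapted to one filtration. Suppose that the sums of conditional variances converge in probability to a finite variable $V$, and that the sums of conditional fourth moments converge in probability to $0$. Then the row sums converge stably to $\sqrt V$ times an independent standard Gaussian.

**Proof of Theorem 2.** Below, $n$ and $n'$ range over the list $n_1,\dots,n_p,N-n_1,\dots,N-n_p$. All these indices tend to infinity, and their differences converge in $\mathbb Z\cup\{\pm\infty\}$. Passing to a subsequence, assume that $n/N\to\kappa(n)$ for each of them. By (3) and (4),
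$$X_n=Y_n+\eta\overline{Y_{N-n}},\qquad\text{where}\quad Y_n=t_nw_na_{N-1,n},\quad t_n^2=\frac{\ell_{n^*}}{\ell_n}\,\frac{b_N}{b_{N-n}}\le1. \tag{13}$$
Each $Y_n$ is the terminal value of a martingale that starts from $0$.

*Covariations.* By (4),
$$t_n^2\,\tau_{N-1,n}=\frac{\ell_{n^*}}{\ell_n}\Big(1-\frac nN\Big)\to1-\kappa(n),$$
because $\ell_{n^*}/\ell_n$ is at most $1$ and tends to $1$ when $\kappa(n)<1$. If $n-n'$ is bounded, then $t_{n'}/t_n\to1$. So Proposition 6 and Lemma 2 show that the covariation of $Y_n$ and $\overline{Y_{n'}}$ converges in probability to
$$(1-\kappa(n))\,\hat\mu\big(\lim(n-n')\big). \tag{14}$$
The covariation of $Y_n$ and $Y_{n'}$ is zero, since $\mathbb E\gamma_k^2=0$.

*Fourth moments.* Put $q_k=w_n^2s_k|a_{k-1,k-n}|^2$. The conditional fourth moments of the increments of $Y_n$ sum to at most $2(\max_{k<N}q_k)\sum_{k<N}q_k$. The last sum is tight by Proposition 6.

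The increments of $K\mapsto\tau_{K,n}$ are at most $s_n/b_n$, which tends to $0$. So for a fixed integer $T$ and large $N$, we can split $(0,N-1]$ into at most $T$ intervals, on each of which $\tau_{\cdot,n}$ increases by at most $2/T$. Applying Proposition 6 at their endpoints gives $\max_{k<N}q_k\le2M/T+o_{\mathbb P}(1)$. Hence $\max_{k<N}q_k\to0$ in probability.

*The limit.* Apply the central limit theorem to real linear combinations of the real and imaginary parts of the $Y_n$. It shows that, jointly with $\mu$, the $Y_n$ converge to a vector which, given $\mu$, is circularly symmetric Gaussian with covariance (14). The variable $\eta$ is independent of $\mu$ and of all the $Y_n$.

By (13), $(X_{n_i})_i$ converges jointly with $(\mu,\eta)$ to a conditionally Gaussian vector $G$. With $\kappa_i=\kappa(n_i)$,
$$\mathbb E[G_i\overline{G_j}\mid\mu,\eta]=(1-\kappa_i)\hat\mu(d_{ij})+\kappa_i\overline{\hat\mu(-d_{ij})}=\hat\mu(d_{ij}),$$
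$$\mathbb E[G_iG_j\mid\mu,\eta]=\eta\,(2-\kappa_i-\kappa_j)\,\hat\mu(e_{ij})=\eta\,\hat\mu(e_{ij}).$$
The last equality holds because $\kappa_i+\kappa_j=1$ whenever $e_{ij}$ is finite. The limit does not depend on the subsequence.

*Moments.* Jensen's inequality and Lemma 3(i) with $m=n-1$ give $\mathbb E|Y_n|^{2q}\le C\,\mathbb E(\|P_{n-1}\|^2/H_{n-1})^q$. By Lemma 1 this is bounded for every $q<1$, which gives the required uniform integrability. ∎

## 8. Proof of Theorem 1

Apply Theorem 2 with $\theta=1$ and $p=1$, and put $d=\lim(2n-N)$. The limit is $W=\pi^{1/4}G_1$. It is rotation invariant because $\eta$ is uniform.

The conditional covariance matrix of $G_1\in\mathbb R^2$ has eigenvalues $\frac12(M\pm|\hat\mu(d)|)$. Writing a standard planar Gaussian vector in polar coordinates gives
$$|W|^2\overset{\text{law}}=\sqrt\pi\,\mathcal E'\,\big(M+|\hat\mu(d)|\cos\phi\big),$$
where $\mathcal E'$ is standard exponential, $\phi$ is a uniform angle, and $\mathcal E',\phi,\mu$ are independent. By (E), $\mathcal E=1/(\sqrt\pi M)$ is standard exponential.

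**The case $|N-2n|\to\infty$.** Passing to subsequences, $d=\pm\infty$. Then $|W|^2$ has the law of $\mathcal E'/\mathcal E$. Its tail is $1/(1+u)$, and $\mathbb E|W|=\Gamma(\frac32)\Gamma(\frac12)=\pi/2$.

**The case $d=0$.** The eigenvalues are $M$ and $0$. So $|W|^2$ has the law of $g^2/\mathcal E$, where $g$ is an independent standard real Gaussian. Its tail is $1-\mathbb Ee^{-g^2/u}=1-\sqrt{u/(u+2)}$, and $\mathbb E|W|=\sqrt{2/\pi}\,\Gamma(\frac12)=\sqrt2$.

**The case $d=\pm1$.** By (E), $\mathcal G=\mathcal E/(1-\rho^2)$ is independent of $\rho$. For $s\ge0$ its moments are therefore $\mathbb E\mathcal G^s=(1+s)\Gamma(1+s)=\Gamma(2+s)$, so $\mathcal G$ has the $\mathrm{Gamma}(2)$ law. The point $\zeta=\rho e^{i\phi}$ is uniform in the unit disc, and
$$|W|^2\overset{\text{law}}=\frac{\mathcal E'}{\mathcal G\,T},\qquad T=\frac{1-|\zeta|^2}{1+\operatorname{Re}\zeta},$$
with $\mathcal E',\mathcal G,T$ independent. For $0\le t\le2$, the set $\{T>t\}$ is the disc with centre $-t/2$ and radius $1-t/2$. So $T$ has density $1-t/2$ on $[0,2]$, and
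$$\mathbb P(|W|^2>u)=\mathbb E\,e^{-u\mathcal GT}=\int_0^2\frac{1-t/2}{(1+ut)^2}\,dt=\frac1u-\frac{\log(1+2u)}{2u^2}.$$
Finally, $\mathbb E|W|=\Gamma(\frac32)^2\,\mathbb E\,T^{-1/2}=\frac\pi4\cdot\frac{4\sqrt2}3=\frac{\sqrt2\,\pi}3$. ∎

**Remark.** We make no claim for $\beta<2$. There the chaos is supercritical and is expected to be atomic, as in [10], so the proofs of Lemmas 1 and 2 do not apply.
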